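\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ACAo}{\mathsf{ACA}_0}
\newcommand{\ATRo}{\mathsf{ATR}_0}
\newcommand{\CA}[1]{\Pi^1_{#1}\text{-}\mathsf{CA}_0}
\newcommand{\Ram}{\text{-}\mathsf{Ram}}
\newcommand{\Det}{\text{-}\mathsf{Det}}
\newcommand{\DET}{\mathsf{DET}_0}
\newcommand{\RR}{\Delta^1_2\text{-}\mathsf{RR}_0}
\newcommand{\PG}{\mathsf{PG}}

\title{On the strength of Ramsey's theorem\\ for $\Delta^1_2$ and $\Sigma^1_2$ classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
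\maketitle

\begin{abstract}
In this paper, we determine the logical strength of Ramsey's theorem for $[\N]^{\N}$ at the second level of the projective hierarchy.
We show that Ramsey's theorem for provably $\Delta^1_2$ classes is equivalent to the determinacy of all finite differences of $\Sigma^0_2$ classes, and hence axiomatizes the $\Pi^1_3$ consequences of $\CA{2}$.
Then we show that the full $\Delta^1_2$ and $\Sigma^1_2$ Ramsey theorems, which are independent of $\mathsf{ZFC}$, have exactly the same $\Pi^1_3$ consequences as $\CA{2}$.
\end{abstract}

\section{Introduction}

Reverse mathematics measures a theorem by the set existence axioms that are needed to prove it.
Ramsey's theorem for classes of infinite sets is a standard example, because its strength grows with the complexity of the class.
It is equivalent to $\ATRo$ for open classes and to $\CA{1}$ for arithmetical classes (see \cite[V.9, VI.6]{Simpson}).
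Tanaka \cite{Tanaka89} showed that the Borel case, due to Galvin and Prikry \cite{GP}, is equivalent to $\Pi^1_1$ transfinite recursion.
He also showed that the analytic case, due to Silver \cite{Silver}, is equivalent to $\Sigma^1_1$ monotone induction, and hence to $\Sigma^0_2$ determinacy \cite{Tanaka91}.

The classification stops at this point.
Ramsey's theorem for $\Delta^1_2$ classes fails in $L$, while the theorem for $\Sigma^1_2$ classes follows from $\mathsf{MA}+\lnot\mathsf{CH}$ (see \cite{Silver,IS}).
Thus neither is equivalent to a comprehension axiom.
Their arithmetical consequences and their consistency strength still make sense, and for provably $\Delta^1_2$ classes there is no independence at all.
So one can ask: \textit{how strong is Ramsey's theorem beyond the analytic classes?}
To our knowledge this has remained open.
The best lower bound we know is the one inherited from Tanaka's theorem, and the known consistency proofs take place in set theory.

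In this paper, we answer the question for $\Delta^1_2$ and $\Sigma^1_2$ classes.
Let $\RR$ be the closure of $\ACAo$ under the rule which infers Ramsey's theorem for a class from a proof that the class is $\Delta^1_2$.
We prove the following.
\begin{enumerate}
\item $\RR$ has the same theorems as $\ACAo+\{(\Sigma^0_2)_n\Det : n\in\omega\}$ (Theorem \ref{main1}).
\item The theories $\ACAo+\Delta^1_2\Ram$, $\ACAo+\Sigma^1_2\Ram$ and $\CA{2}+\Sigma^1_2\Ram$ all have the same $\Pi^1_3$ theorems as $\CA{2}$ (Theorem \ref{main2}).
\end{enumerate}
The first result extends the correspondence between Ramsey's theorem and determinacy from $\Sigma^0_2$ games to the whole finite difference hierarchy.
To pass between this hierarchy and $\CA{2}$, we use a conservation theorem of Ko{\l}odziejczyk and Michalewski \cite{KM}, which strengthens work of M\"ollerfeld \cite{Moellerfeld} and of Heinatsch and M\"ollerfeld \cite{HM}.

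The main step is the lower bound.
It is well known that a fast-growing function turns a $\Sigma^1_1$ question into an arithmetical one by K\H{o}nig's lemma.
Solovay \cite{Solovay} and Tanaka \cite{Tanaka89} exploited this for $\Sigma^1_1$ inductive definitions.
We show that the phenomenon occurs at every level of the parity hierarchy.
If the moves of one player are bounded by a fast-growing function, then the lowest priority of a parity game can be removed.
If the function grows fast enough, then the simpler game bounds the length of the induction which solves the original one.
For the upper bound, we adapt Mathias forcing \cite{Mathias} to models of $\CA{2}$.

\section{Preliminaries}

We follow Simpson \cite{Simpson} for subsystems of second-order arithmetic.
The symbol $\omega$ denotes the standard natural numbers, and $\N$ denotes the numbers of the theory or model at hand.
Finite sets and sequences are identified with their codes.
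For $f\in\N^{\N}$, $f[k]$ is the initial segment of length $k$.
For an infinite set $Y$, $Y[k]$ is the set of its first $k$ elements.
The class of infinite subsets of $H$ is denoted by $[H]^{\N}$.

We freely use that $\ACAo$ proves K\H{o}nig's lemma and arithmetical transfinite induction, and that $\CA{1}$ proves $\Sigma^1_1$ choice, open determinacy and the comparability of well-orders.
We also use that $\CA{2}$ proves $\Sigma^1_2$ choice and proves that every set belongs to a coded $\beta_2$-model \cite[VII.6.9, VII.7.4]{Simpson}.

\subsection{Ramsey's theorem and determinacy}

\begin{definition}
An infinite set $H$ is \textit{homogeneous} for $\varphi(Y)$ if $\varphi$ holds for all $Y\in[H]^{\N}$ or fails for all $Y\in[H]^{\N}$.
Below, $\varphi$ and $\psi$ range over $\Sigma^1_2$ formulas, and $Y$ ranges over $[\N]^{\N}$.
\begin{itemize}
\item $\Sigma^1_2\Ram$ asserts that every $\varphi(Y)$, with any parameters, has a homogeneous set.
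\item $\Delta^1_2\Ram$ asserts the same under the hypothesis $\forall Y(\varphi(Y)\leftrightarrow\lnot\psi(Y))$.
\item $\RR$ is the least theory containing $\ACAo$ with the following property. If it proves $\forall X\forall Y(\varphi(X,Y)\leftrightarrow\lnot\psi(X,Y))$, where all free variables are displayed, then it proves that $\varphi(X,\cdot)$ has a homogeneous set for every $X$.
\end{itemize}
\end{definition}

Clearly, $\RR\subseteq\ACAo+\Delta^1_2\Ram\subseteq\ACAo+\Sigma^1_2\Ram$.

\begin{theorem}[{\cite[VI.6.4]{Simpson}}]\label{arith}
Over $\ACAo$, $\CA{1}$ is equivalent to the assertion that every arithmetical formula has a homogeneous set.
\end{theorem}

A formula is $(\Sigma^0_2)_n$ if it has the form $\varphi_1\land\lnot(\varphi_2\land\lnot(\cdots\varphi_n))$ with each $\varphi_j\in\Sigma^0_2$.
We write $(\Sigma^0_2)_n\Det$ for the determinacy of all games on $\N$ with such a payoff, parameters allowed.
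This is a $\Pi^1_3$ sentence.
Put $\DET=\ACAo+\{(\Sigma^0_2)_n\Det:n\in\omega\}$.

\begin{theorem}\label{cons}
\begin{enumerate}
\item (\cite{MT,HM}) $\CA{2}$ proves every axiom of $\DET$.
\item (\cite[Section 6]{KM}, extending \cite{Moellerfeld,HM}) Every $\Pi^1_3$ sentence provable in $\CA{2}$ is provable in $\DET$.
\end{enumerate}
\end{theorem}

See Pacheco and Yokoyama \cite{PY} for another approach to this connection, via chains of coded models.

\subsection{Constructible sets}

Let $L(X)$ be the class of sets and functions constructible from $X$, as developed in \cite[VII.4]{Simpson}.
It is closed under Turing reducibility and has a canonical well-ordering $<_X$.

\begin{lemma}\label{L}
($\CA{1}$) Let $\theta(g)$ be a $\Pi^1_1$ formula.
\begin{enumerate}
\item If $X$ is the only set parameter of $\theta$ and $\exists g\,\theta(g)$ holds, then $\theta(g)$ holds for some $g\in L(X)$.
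\item Let $\theta$ have arbitrary parameters. If some $g\in L(X)$ satisfies $\theta$, then there is a $<_X$-least one. The assertion that $g$ is this least element is $\Sigma^1_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first clause is Shoenfield's theorem, which is proved within $\CA{1}$ in \cite[VII.4]{Simpson}.
For the second, recall that each element of $L(X)$ belongs to a countable level of $L(X)$.
The levels are initial segments of $<_X$, and being a code of a level with its ordering is $\Sigma^1_2$.
By $\Pi^1_1$ comprehension, we can take the least element of a level satisfying $\theta$.
By $\Sigma^1_1$ choice, the assertion that all earlier elements of the level fail $\theta$ is $\Sigma^1_1$.
\end{proof}

We write $g\le^* h$ if there is $p$ such that $g(x)\le h(x)+p$ for all $x$.
We say $h$ \textit{dominates} $L(X)$ if $g\le^* h$ for every function $g\in L(X)$.

\subsection{Parity games}

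\begin{definition}
($\ACAo$) A \textit{parity game} is a triple $\G=(T,o,\Omega)$, where $T\subseteq\N^{<\N}$ is a tree, $o:T\to\{0,1\}$, and $\Omega:T\to\N$ is bounded.
We call $\Omega(s)$ the \textit{priority} of the position $s$.
At $s$, player $o(s)$ moves to a child of $s$ in $T$, and loses if there is none.
An infinite play is won by player $0$ if the largest priority occurring infinitely often is even, and by player $1$ otherwise.

A strategy is a function $\sigma:\N\to\N$, which prescribes the move from $s$ to $s^\frown\sigma(s)$.
A winning strategy is required to prescribe legal moves along all plays consistent with it.
A \textit{solution} of $\G$ consists of a set $W\subseteq T$ and a sequence $\langle\sigma_t\rangle_{t\in T}$ such that $\sigma_t$ wins from $t$ for player $0$ if $t\in W$, and for player $1$ otherwise.

For $n\in\omega$, $\PG_n$ asserts that every parity game with priorities in $\{0,\dots,n\}$ has a solution.
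\end{definition}

Being a solution is a $\Pi^1_1$ property.
The two players cannot both have winning strategies from the same position.
By exchanging the players, $\PG_n$ also applies to games with priorities in $\{1,\dots,n+1\}$.
A family of games can be solved at once by placing them under a common root.

\begin{lemma}\label{base}
$\CA{1}$ proves $\PG_0$. For $n\ge1$, $\ACAo+\PG_n$ proves $(\Sigma^0_2)_n\Det$.
\end{lemma}
\begin{proof}
Suppose that all priorities are $0$.
The set $W$ of positions from which player $0$ has a winning strategy is $\Sigma^1_1$, so it exists.
Player $0$ wins from $W$ by staying in $W$.
Consider the game in which player $0$ first chooses $t\notin W$ and then $\G$ is played from $t$.
Player $0$ has no winning strategy in it, so player $1$ has one by open determinacy.
This gives a solution.

Next, let a $(\Sigma^0_2)_n$ payoff be given by $\varphi_1,\dots,\varphi_n$.
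A play $x$ satisfies it if and only if $r$ is odd, where $r\le n$ is the largest number such that $\varphi_1(x),\dots,\varphi_r(x)$ all hold.
By the normal form for $\Pi^0_2$ formulas, there are sets $S_j$ such that $\lnot(\varphi_1\land\dots\land\varphi_j)(x)$ holds if and only if $x[k]\in S_j$ for infinitely many $k$.
Put $\Omega(s)=n+1-\min\{j:s\in S_j\}$, and $\Omega(s)=0$ if there is no such $j$.
The largest priority occurring infinitely often along $x$ is then $n-r$.
So the game is a parity game, up to the names of the players.
\end{proof}

\section{Dominating functions and parity games}

In this section, we show that a dominating function allows us to solve games with one more priority.

\begin{theorem}\label{step}
Let $n\ge1$. Then $\CA{1}+\PG_{n-1}$ proves the following.
If $\G$ is a parity game with priorities in $\{0,\dots,n\}$ and some function dominates $L(\G)$, then $\G$ has a solution.
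\end{theorem}

Throughout the section we reason in $\CA{1}+\PG_{n-1}$.
We fix $\G=(T,o,\Omega)$ as in the theorem and a function $h$ dominating $L(\G)$.

\subsection{Removing the highest priority}

We begin with the usual induction for parity games (cf.\ \cite{EJ,Zielonka}).
Let $C$ be the set of positions of priority $n$, which we call \textit{checkpoints}.
Let $P$ be the player who loses the plays with infinitely many checkpoints, and let $O$ be the other player.

\begin{definition}
Let $Z\subseteq C$ and $t\in T$.
The game $\G[Z,t]$ is played like $\G$ from $t$, but it stops when a checkpoint $c\ne t$ is reached.
In that case $P$ wins if and only if $c\in Z$.
All other plays have the same winner as in $\G$.

A \textit{$Z$-solution} consists of a set $\Gamma\subseteq T$ and strategies $\langle\sigma_t\rangle_{t\in T}$ such that $\sigma_t$ wins $\G[Z,t]$ for $P$ if $t\in\Gamma$, and for $O$ otherwise.
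The set $\Gamma$ is determined by $Z$, and we denote it by $\Gamma(Z)$.

A \textit{hierarchy} along a well-order $\alpha$ is a sequence which gives, for each $\beta\in\alpha$, a set $Z_\beta$ and a $Z_\beta$-solution, such that
\[
Z_\beta=C\cap\bigcup_{\gamma<\beta}\Gamma(Z_\gamma).
\]
It \textit{closes} at $\beta$ if $C\cap\Gamma(Z_\beta)\subseteq Z_\beta$.
\end{definition}

Being a hierarchy along a well-order is $\Pi^1_1$.
Given two hierarchies, one of the sequences $\langle Z_\beta\rangle_\beta$ is an initial segment of the other, up to the isomorphism comparing the well-orders.
This follows by arithmetical transfinite induction.

\begin{lemma}\label{exists}
There is a hierarchy along every well-order $\alpha$.
\end{lemma}
\begin{proof}
For $t\in T$ and $\beta\in\alpha$, consider the following game.
The players play $\G$ from $t$, with a counter whose initial value is $\beta$.
Whenever a checkpoint other than $t$ is reached, $P$ must lower the counter before the play continues, and he loses if he cannot.
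Give priority $0$ to the checkpoints and to the additional positions, and keep the other priorities.
All priorities are now below $n$, so $\PG_{n-1}$ solves these games simultaneously.

Let $\Gamma_\beta$ be the set of $t$ such that $P$ wins the game for $(t,\beta)$.
Put $Z_\beta=C\cap\bigcup_{\gamma<\beta}\Gamma_\gamma$.
After a checkpoint $c$ is reached and the counter is set to $\gamma$, the rest of the game is a copy of the game for $(c,\gamma)$.
Thus a winning strategy of $P$ for $(t,\beta)$ can only reach its first checkpoint inside $Z_\beta$, and a winning strategy of $O$ can only reach it outside $Z_\beta$.
So the initial parts of the winning strategies, together with $\Gamma_\beta$, form a $Z_\beta$-solution.
\end{proof}

\begin{lemma}\label{closes}
If some hierarchy closes, then $\G$ has a solution.
\end{lemma}
\begin{proof}
Suppose that a hierarchy closes at $\beta$, and put $Z=Z_\beta$.

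Let $t\notin\Gamma(Z)$.
Player $O$ follows the strategy for $\G[Z,t]$.
If a checkpoint $c$ is reached, then $c\notin Z$ and hence $c\notin\Gamma(Z)$.
So $O$ can continue with the strategy for $\G[Z,c]$, and so on.
The resulting play either has infinitely many checkpoints or eventually follows a single one of these strategies.
In both cases $O$ wins.

Let $t\in\Gamma(Z)$.
Player $P$ follows the strategy for $\G[Z,t]$.
At each later checkpoint $c$, he takes the least $\gamma$ with $c\in\Gamma(Z_\gamma)$ and switches to the strategy for $\G[Z_\gamma,c]$.
Since $c\in Z_\delta$ for the stage $\delta$ used just before, such a $\gamma$ exists and $\gamma<\delta$.
So there are only finitely many switches, and $P$ wins.

These strategies are arithmetical in the hierarchy, uniformly in $t$.
\end{proof}

We say $Z\subseteq C$ is \textit{tame} if there is a $Z$-solution such that $\sigma_t\le^*h$ for all $t$.

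\begin{lemma}\label{tame}
If a hierarchy does not close at $\beta$, then $Z_\beta$ is tame.
\end{lemma}
\begin{proof}
Take $c\in C\cap\Gamma(Z_\beta)\setminus Z_\beta$.
The assertion that there is a hierarchy $\langle Z'_\gamma\rangle_\gamma$ with a stage $\gamma$ such that $c\in\Gamma(Z'_\gamma)\setminus Z'_\gamma$ is true and $\Sigma^1_2$ in $\G$.
By Lemma \ref{L}, there is such a hierarchy in $L(\G)$.
Each of its strategies belongs to $L(\G)$, so $Z'_\gamma$ is tame.
A hierarchy has at most one stage at which $c$ enters in this way, and the two hierarchies are comparable.
Hence $Z'_\gamma=Z_\beta$.
\end{proof}

\subsection{Removing the lowest priority}

We next use $h$ to compress each stretch of priority $0$ into a single round.

\begin{definition}
Let $t\in T$.
A position $s\succeq t$ is \textit{inner} for $t$ if $\Omega(r)=0$ whenever $t\prec r\preceq s$.
In particular, $t$ is inner.
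A child of an inner position is an \textit{exit} if its priority is positive.

For $p\in\N$, a \textit{$(t,p)$-fence} is a finite subtree $F$ with root $t$, consisting of inner positions and exits, such that for every inner $s\in F$:
\begin{itemize}
\item if $o(s)=1$, then exactly one child of $s$ belongs to $F$;
\item if $o(s)=0$, then the children of $s$ in $F$ are exactly the $s^\frown m\in T$ with $m\le h(s)+p$.
\end{itemize}

The game $\G^h$ is played in rounds, each of which starts with a \textit{current position} $t\in T$.
First player $0$ chooses $p\in\N$.
Then player $1$ chooses a $(t,p)$-fence.
Finally player $0$ chooses an exit $s$ in this fence, and $s$ becomes the current position.
A player who cannot move loses.
The position of $\G^h$ just after the choice of $s$ has priority $\Omega(s)$, and all other positions have priority $1$.
\end{definition}

An infinite play of $\G^h$ determines an infinite play of $\G$.
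After the start, the positions of positive priority in the latter are exactly the chosen exits.
Hence the two plays have the same winner.
We say that a play of $\G^h$ \textit{reaches} a checkpoint $c$ if $c$ is chosen as an exit.

\begin{lemma}\label{transfer}
Let $Z$ be tame, and let player $i$ be the winner of $\G[Z,t]$.
Then $i$ has a strategy in $\G^h$ from $t$ such that every play consistent with it satisfies one of the following.
\begin{enumerate}
\item It reaches no checkpoint and is won by $i$.
\item It reaches a checkpoint, and the first such checkpoint belongs to $Z$ if $i=P$, and lies outside $Z$ if $i=O$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a winning strategy $\sigma$ for $i$ in $\G[Z,t]$ and a number $p_0$ such that $\sigma(s)\le h(s)+p_0$ for all $s$.
We describe how $i$ keeps the current position consistent with $\sigma$ until a checkpoint is reached.

Suppose $i=0$.
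Player $0$ always chooses $p_0$.
Given a fence $F$, start from its root.
Follow $\sigma$ at the inner positions of player $0$, and take the unique child in $F$ at the inner positions of player $1$.
This walk stays in $F$ by the choice of $p_0$.
Since $F$ is finite, it arrives at an exit, which player $0$ chooses.

Suppose $i=1$, and let $p$ be given.
Let $F$ consist of the inner positions and exits that can be reached from the current position when player $1$ follows $\sigma$ and player $0$ makes only moves $m\le h(s)+p$ at $s$.
Then $F$ is a finitely branching tree.
An infinite path through $F$ would give a play of $\G[Z,t]$ which is consistent with $\sigma$ and whose priorities are eventually $0$.
This is impossible, since $\sigma$ is winning for player $1$.
By K\H{o}nig's lemma, $F$ is finite.
So $F$ is a fence, and player $1$ chooses it.

In both cases, $i$ is never stuck before the first checkpoint, and the underlying play of $\G$ follows $\sigma$ up to that point.
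The conclusion follows because $\sigma$ wins $\G[Z,t]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
By Lemma \ref{closes}, it is enough to show that some hierarchy closes.
Suppose not.
Then every stage of every hierarchy is tame by Lemma \ref{tame}.

The priorities of $\G^h$ lie in $\{1,\dots,n\}$, so $\PG_{n-1}$ solves it for all starting positions.
Let $V$ be the set of $t\in T$ from which $P$ wins $\G^h$, and let $\langle\tau_t\rangle_{t\in V}$ be winning strategies for $P$.

Let $B$ be the tree consisting of the empty sequence $\varepsilon$ and all sequences $\langle\pi_0,\dots,\pi_k\rangle$ of the following kind.
The first term $\pi_0$ is the starting position of $\G^h$ for some $t\in V$.
Each $\pi_{j+1}$ is a finite play which extends $\pi_j$, is consistent with $\tau_t$, and ends when the first checkpoint after $\pi_j$ is reached.
Since $\tau_t$ is winning for $P$, $B$ is well-founded.
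Let $\alpha$ be the Kleene--Brouwer ordering of $B$, whose largest element is $\varepsilon$.
By Lemma \ref{exists}, take a hierarchy $\langle Z_b\rangle_{b\in\alpha}$.
We prove two claims by arithmetical transfinite induction along $\alpha$.

\medskip\noindent
\textbf{Claim 1.} $\Gamma(Z_b)\subseteq V$ for all $b\in B$.

By the induction hypothesis, $Z_b\subseteq V$.
Let $t\in\Gamma(Z_b)$.
In $\G^h$ from $t$, let $P$ follow the strategy of Lemma \ref{transfer} for $Z_b$.
If a first checkpoint $c$ is reached, then $c\in Z_b\subseteq V$, and $P$ continues with $\tau_c$.
This strategy is winning, so $t\in V$.

\medskip\noindent
\textbf{Claim 2.} If $b=\langle\pi_0,\dots,\pi_k\rangle\in B$ and $t_b$ is the current position at the end of $\pi_k$, then $t_b\in\Gamma(Z_b)$.

Otherwise $O$ wins $\G[Z_b,t_b]$.
Continue the play $\pi_k$ as follows.
Player $P$ keeps following the winning strategy $\tau_t$ associated with $\pi_0$, and $O$ follows the strategy of Lemma \ref{transfer} for $Z_b$ and $t_b$.
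This play is not won by $O$, so it reaches a next checkpoint $c$, and $c\notin Z_b$.
The play up to $c$ gives a child $b'$ of $b$ with $t_{b'}=c$.
Since $b'<b$ in $\alpha$, the induction hypothesis gives $c\in\Gamma(Z_{b'})$.
Hence $c\in Z_b$, a contradiction.

\medskip
Every $t\in V$ equals $t_b$ for some $b\in B$ of length $1$.
So Claim 2 gives $C\cap V\subseteq Z_\varepsilon$.
By Claim 1,
\[
C\cap\Gamma(Z_\varepsilon)\subseteq C\cap V\subseteq Z_\varepsilon .
\]
Thus the hierarchy closes at $\varepsilon$, contrary to our assumption.
\end{proof}

\section{From Ramsey's theorem to determinacy}

In this section, we combine Theorem \ref{step} with a coloring by the least function that a set fails to outgrow.
Colorings of this kind are familiar from the set theory of $\Delta^1_2$ classes (cf.\ \cite{IS}).

\begin{definition}
For $g\in\N^{\N}$, put $\hat g(y)=\max_{x\le y}g(x)$.
An infinite set $Y$ \textit{outgrows} $g$ if, for all but finitely many $y\in Y$, the next element of $Y$ after $y$ is greater than $\hat g(y)$.
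\end{definition}

This relation is arithmetical and is invariant under finite changes of $Y$.
Let $h_Y(x)$ be the second element of $\{y\in Y:y\ge x\}$.
If $Y$ outgrows $g$, then $g\le^*h_Y$.

\begin{lemma}\label{color}
($\ACAo$) Suppose that a formula assigns a function $g_Y$ to each $Y\in[\N]^{\N}$, and that $g_Y$ is invariant under finite changes of $Y$.
Let $\chi(Y)$ be the formula $\hat g_Y(y_0)<y_1$, where $y_0<y_1$ are the first two elements of $Y$.
If $H$ is homogeneous for $\chi$, then $H$ outgrows $g_H$.
\end{lemma}
\begin{proof}
Put $g=g_H$, and suppose that $H$ does not outgrow $g$.
Take $y\in H$ such that the next element of $H$ is at most $\hat g(y)$.
Then $\chi$ fails for $\{x\in H:x\ge y\}$ and holds for $\{y\}\cup\{x\in H:x>\hat g(y)\}$, because both sets differ finitely from $H$.
\end{proof}

\begin{theorem}\label{lower}
$\RR$ proves $\PG_n$ for every $n\in\omega$. Hence $\DET\subseteq\RR$.
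\end{theorem}
\begin{proof}
By Theorem \ref{arith}, $\RR$ contains $\CA{1}$, so it proves $\PG_0$.
Let $n\ge1$, and assume that $\RR$ proves $\PG_{n-1}$.
We regard each set $X$ as a parity game $\G$ with priorities in $\{0,\dots,n\}$, using a fixed trivial game when $X$ does not code one.

Reason in $\RR$.
For any $\G$ and $Y$, there is $g\in L(\G)$ such that
\begin{equation}\label{eq}
g\text{ codes a solution of }\G,\quad\text{or}\quad Y\text{ does not outgrow }g.
\end{equation}
Indeed, if $Y$ outgrows every function in $L(\G)$, then $h_Y$ dominates $L(\G)$.
So $\G$ has a solution by Theorem \ref{step}, and it has one in $L(\G)$ by Lemma \ref{L}.

The condition \eqref{eq} is $\Pi^1_1$.
Let $g_Y$ be the $<_{\G}$-least $g\in L(\G)$ satisfying it, and define $\chi(\G,Y)$ as in Lemma \ref{color}.
By Lemma \ref{L}, both $\chi$ and $\lnot\chi$ are equivalent to $\Sigma^1_2$ formulas, provably in $\RR$.
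So the rule applies, and $\RR$ proves that $\chi(\G,\cdot)$ has a homogeneous set $H$ for every $\G$.
Since $g_Y$ is invariant under finite changes of $Y$, $H$ outgrows $g_H$.
By \eqref{eq}, $g_H$ codes a solution of $\G$.
This proves $\PG_n$.

The last assertion follows from Lemma \ref{base}.
\end{proof}

\section{Mathias forcing over $\CA{2}$}

In this section, we extend a countable model of $\CA{2}$ to a model of $\Sigma^1_2\Ram$.
The combinatorics follows Galvin and Prikry \cite{GP} and Mathias \cite{Mathias}.
Forcing with continuous names over models of second-order arithmetic has been used, for example, by Dorais \cite{Dorais}.
Our task is to keep the whole construction within $\Pi^1_2$ comprehension.

\subsection{Deciding $\Sigma^1_2$ formulas}

A \textit{condition} is a pair $(s,H)$, where $s$ is finite, $H$ is infinite, and every element of $s$ is below $\min H$.
Its \textit{cube} is $[s,H]=\{Y\in[\N]^{\N}:s\subseteq Y\subseteq s\cup H\}$.
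A condition is \textit{stronger} than another if its cube is contained in the cube of the other.
For a finite set $t$, $H/t$ denotes the set of elements of $H$ above all elements of $t$.
We put $\max\varnothing=0$.

A \textit{name} is a function $F$ from finite sets to finite sequences which is monotone with respect to end extension.
We put $F(Y)=\bigcup_kF(Y[k])$, and we say $F$ is \textit{total} on $Y$ if the lengths of the $F(Y[k])$ are unbounded.
Sets are identified with their characteristic functions when they occur as values of names.

For a set $R$, let
\[
\Phi_R(e,Y)\equiv\exists z\in\N^{\N}\,\forall w\in\N^{\N}\,\exists k\ (e,Y[k],z[k],w[k])\in R .
\]
We call such a $z$ a \textit{witness}.
Over $\ACAo$, every $\Sigma^1_2$ formula in $e$ and $Y$ is equivalent to $\Phi_R(e,Y)$ for some $R$ computable from the parameters.
The formula may also mention $F(Y)$ for a name $F$, as long as we consider only those $Y$ on which $F$ is total.

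\begin{definition}
A condition $(s,H)$ \textit{certifies} $\Phi_R(e,\cdot)$ if there is a name $F$ such that, for all $Y\in[s,H]$, $F$ is total on $Y$ and $F(Y)$ is a witness of $\Phi_R(e,Y)$.
It \textit{refutes} $\Phi_R(e,\cdot)$ if no stronger condition certifies it.
It \textit{decides} $\Phi_R(e,\cdot)$ if it certifies or refutes it.
\end{definition}

The requirement on $F$ is $\Pi^1_1$, so certification is $\Sigma^1_2$.
Both certification and refutation pass to stronger conditions.
If $R$ does not depend on the coordinate for $z$, then certification just means that the formula holds throughout the cube.

\begin{lemma}\label{decide}
($\CA{2}$) For every $R$ and $(s,H)$, there is an infinite $K\subseteq H$ such that $(s\cup t,K/t)$ decides $\Phi_R(e,\cdot)$ whenever $t\subseteq K$ is finite and $e\le\max t$.
In particular, $(s,K)$ decides $\Phi_R(0,\cdot)$.
\end{lemma}
\begin{proof}
Say that $H'$ \textit{settles} $(t,e)$ if either $(s\cup t,H')$ certifies $\Phi_R(e,\cdot)$, or no $(s\cup t,H'')$ with $H''\subseteq H'$ does.
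This passes to infinite subsets of $H'$.

Take a coded $\beta_2$-model $M$ containing $R$ and $H$.
By $\Sigma^1_2$ comprehension, the certification relation for conditions in $M$ is a set.
If $H'\in M$ has a subset which gives a certification, then it has such a subset in $M$.
So, by arithmetical recursion on indices in $M$, we obtain infinite sets $H\supseteq H_0\supseteq H_1\supseteq\cdots$ with minima $k_0<k_1<\cdots$ such that
\begin{itemize}
\item $H_0$ settles $(\varnothing,0)$;
\item $H_{j+1}$ settles all $(t,e)$ with $k_j\in t\subseteq\{k_0,\dots,k_j\}$ and $e\le k_j$.
\end{itemize}
Put $K_0=\{k_j:j\in\N\}$.
For finite $t\subseteq K_0$ and $e\le\max t$, the set $K_0/t$ settles $(t,e)$.
Say that $t$ \textit{accepts} $e$ if $(s\cup t,K_0/t)$ certifies $\Phi_R(e,\cdot)$, and that $t$ \textit{rejects} $e$ otherwise.
By $\Sigma^1_2$ comprehension and choice, this relation is a set, and we can choose a certifying name $F_{t,e}$ for each accepting pair.

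Suppose that $t$ rejects $e$.
Then the set $K'$ of all $k\in K_0/t$ such that $t\cup\{k\}$ accepts $e$ is finite.
Otherwise $(s\cup t,K')$ would certify $\Phi_R(e,\cdot)$ by the name which reads the first element $k$ of $Y\setminus(s\cup t)$ and then applies $F_{t\cup\{k\},e}$.

Hence, by arithmetical recursion, there is an infinite $K\subseteq K_0$ such that whenever $t\subseteq K$ rejects $e$ and $k\in K/t$, the set $t\cup\{k\}$ also rejects $e$.
If $t\subseteq K$ rejects $e$, then by induction all its end extensions within $K$ reject $e$.
Therefore $(s\cup t,K/t)$ refutes $\Phi_R(e,\cdot)$.
\end{proof}

The next lemma is Silver's theorem together with a continuous choice of witnesses.

\begin{lemma}\label{unif}
($\CA{2}$) Let $\theta(Y,w)$ be arithmetical, and let $(s,H)$ be a condition.
There is an infinite $K'\subseteq H$ such that one of the following holds.
\begin{enumerate}
\item No $Y\in[s,K']$ satisfies $\exists w\,\theta(Y,w)$.
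\item There is a name $E$, total on $[s,K']$, such that $\theta(Y,E(Y))$ holds for all $Y\in[s,K']$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Kleene normal form, we may assume that $\theta(Y,w)$ says that $w$ is a path through a tree $U(Y)$, where the truth of $u\in U(Y)$ depends only on $Y[|u|]$.
Let $\Psi(u,Y)$ say that no path through $U(Y)$ extends $u$.
Write $\Psi$ as some $\Phi_R$ which does not depend on $z$, coding the empty sequence $\varepsilon$ by $0$.
Take $K$ from Lemma \ref{decide}.
If $(s,K)$ certifies $\Psi(\varepsilon,\cdot)$, then the first alternative holds.
So assume that it refutes $\Psi(\varepsilon,\cdot)$.

For finite $t\subseteq K$, call $(t,u)$ \textit{good} if $(s\cup t,K/t)$ refutes $\Psi(u,\cdot)$.
The good pairs form a set.
If $(t,u)$ is good, then $u\in U(Y)$ for all $Y\in[s\cup t,K/t]$.
Otherwise a long initial segment of $Y$ would give a stronger condition certifying $\Psi(u,\cdot)$.

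Define a name $E$ by the following search on $Y\in[s,K]$, starting from $(\varnothing,\varepsilon)$.
From a good pair $(t,u)$, look for the shortest initial segment $t'\supsetneq t$ of $Y\setminus s$ such that $(t',u^\frown m)$ is good for some $m$.
Take the least such $m$, output it, and continue from $(t',u^\frown m)$.
Whenever $E$ is total on $Y$, $E(Y)$ is a path through $U(Y)$.

By Theorem \ref{arith}, there is an infinite $K'\subseteq K$ such that $E$ is total on all members of $[s,K']$ or on none.
It remains to find one member on which it is total.

Let $(t,u)$ be good with $t\subseteq K'$.
We claim that $(t',u^\frown m)$ is good for some $m$ and some proper end extension $t'\subseteq K'$ of $t$.
Suppose not.
Let $Y\in[s\cup t,K'/t]$ and $m\in\N$.
For a long initial segment $t'$ of $Y\setminus s$, the condition $(s\cup t',K/t')$ decides $\Psi(u^\frown m,\cdot)$ and does not refute it.
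Hence $\Psi(u^\frown m,Y)$ holds.
Since $m$ was arbitrary, $\Psi(u,Y)$ holds.
So $(s\cup t,K'/t)$ certifies $\Psi(u,\cdot)$, which contradicts the goodness of $(t,u)$.

Using the claim repeatedly, with $t'$ minimal under end extension and $m$ least each time, we build $Y\in[s,K']$ on which $E$ is total.
\end{proof}

\subsection{Generic extensions}

Let $\M=(\N,S)$ be a countable model of $\CA{2}$.
Let $\F$ be a filter of conditions of $\M$ which meets every dense collection definable in $\M$ with parameters.
Such a filter exists through any given condition.
Let $G$ be the union of the first components of the members of $\F$.
Then $G[k]$ is a finite set of $\M$ for every $k\in\N$.

Let $S[G]$ consist of the sets whose characteristic function is $F(G)$ for a name $F\in S$ total on $G$.
Put $\M[G]=(\N,S[G])$.
Then $S\cup\{G\}\subseteq S[G]$, and $S[G]$ is closed under joins.
The bounded initial segments of each member of $S[G]$ are coded in $\N$, so $\M[G]$ satisfies the induction axiom.
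In what follows, statements about cubes and certification are evaluated in $\M$.

\begin{lemma}\label{pi02}
Let $R\in S$.
Then $\forall e\exists k\,(e,G[k])\in R$ holds if and only if there is a condition in $\F$ such that $\forall e\exists k\,(e,Y[k])\in R$ holds throughout its cube.
\end{lemma}
\begin{proof}
If there is such a condition, then for each $e$ the conditions $(t,K)$ such that $(e,t')\in R$ for some initial segment $t'$ of $t$ are dense below it.
So $G$ has the property.

For the converse, call a condition \textit{positive} if the property holds throughout its cube.
Call it \textit{negative} if there is $e$ such that no $Y$ in its cube satisfies $\exists k\,(e,Y[k])\in R$.
If $\F$ contains a negative condition, then $G$ does not have the property.
So it is enough to show that the conditions which are positive or negative are dense.

Suppose that no condition stronger than $(s,H)$ is negative.
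For every infinite $K\subseteq H$, we can then build a member of $[s,K]$ with the property, by treating $e=0,1,\dots$ in turn.
By Theorem \ref{arith}, some $(s,K)$ with $K\subseteq H$ is positive.
\end{proof}

\begin{lemma}\label{ext}
\begin{enumerate}
\item For $R\in S$, $\M[G]\models\Phi_R(e,G)$ if and only if some condition in $\F$ certifies $\Phi_R(e,\cdot)$.
\item $\M[G]\models\CA{2}$.
\item $\Sigma^1_2$ formulas with parameters from $\M$ are absolute between $\M$ and $\M[G]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $R\in S$, let $D_R$ be the set of $e$ such that some condition in $\F$ certifies $\Phi_R(e,\cdot)$.
We first show that $D_R\in S[G]$.
By density, $\F$ contains a condition $(s,K)$ as in Lemma \ref{decide}.
For finite $t\subseteq K$, let $F(s\cup t)$ be the binary sequence of length $\max t+1$ whose $e$-th entry is $1$ exactly when $(s\cup t,K/t)$ certifies $\Phi_R(e,\cdot)$.
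Since these conditions decide the formulas in question, $F$ is monotone, and it extends to a name in $S$.
If $s\cup t$ is an initial segment of $G$, then $(s\cup t,K/t)\in\F$.
Hence $F(G)=D_R$.

A $\Sigma^0_1$ formula with parameters from $\M[G]$ is equivalent to $\exists k\,(e,G[k])\in R$ for some $R\in S$.
Regard it as a formula $\Phi_R$ which depends on neither $z$ nor $w$.
By Lemma \ref{pi02}, the set it defines is $D_R$.
Therefore $\M[G]\models\ACAo$.
In particular, the total functions of $\M[G]$ are exactly the values at $G$ of the names in $S$ that are total on $G$.

(1) For names $F$ and $E$, let $\eta_{F,E}(Y)$ say that both are total on $Y$ and that
\[
\forall k\ (e,Y[k],F(Y)[k],E(Y)[k])\notin R.
\]
Both $\eta_{F,E}$ and the totality of a name have the form treated in Lemma \ref{pi02}.

Suppose that a condition in $\F$ certifies $\Phi_R(e,\cdot)$ by $F$.
Then $F$ is total on $G$.
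If $F(G)$ were not a witness in $\M[G]$, then $\eta_{F,E}(G)$ would hold for some $E$.
So $\eta_{F,E}$ would hold throughout the cube of a stronger condition in $\F$, which is impossible.

Conversely, suppose that $F(G)$ is a witness in $\M[G]$.
Take a condition in $\F$ on whose cube $F$ is total.
Below it, apply Lemma \ref{unif} densely to the formula $\forall k\,(e,Y[k],F(Y)[k],w[k])\notin R$.
Some condition in $\F$ satisfies one of the two alternatives.
The second would give $\eta_{F,E}(G)$ for some $E$.
So the first holds, and this condition certifies $\Phi_R(e,\cdot)$ by $F$.

(2) Since $\M[G]\models\ACAo$, every $\Sigma^1_2$ formula with parameters from $\M[G]$ is equivalent there to $\Phi_R(e,G)$ for some $R\in S$.
By (1), it defines $D_R\in S[G]$.

(3) Suppose that $R$ does not depend on the coordinate for $Y$.
Then any given condition certifies $\Phi_R(e,\cdot)$ if and only if this formula is true in $\M$.
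Now apply (1).
\end{proof}

\begin{lemma}\label{subsets}
If $(\varnothing,H)\in\F$ refutes $\Phi_R(0,\cdot)$, then $\M[G]\models\forall Y\in[G]^{\N}\,\lnot\Phi_R(0,Y)$.
\end{lemma}
\begin{proof}
Suppose that $F(G)$ is an infinite subset of $G$ and that $\Phi_R(0,F(G))$ holds in $\M[G]$.
By Lemmas \ref{pi02} and \ref{ext}, there are a condition $(s,K)\in\F$ stronger than $(\varnothing,H)$ and a name $A$ with the following property in $\M$.
For every $Y\in[s,K]$, $F(Y)$ is an infinite subset of $Y$, and $A(Y)$ is a witness of $\Phi_R(0,F(Y))$.

Work in $\M$.
Apply Lemma \ref{unif} to the condition $(\varnothing,K)$ and the following $\Sigma^1_1$ formula in $Y'$:
\[
\exists Y\,\bigl(Y\in[s,K]\land F(Y)\setminus s=Y'\bigr).
\]
Let $K'\subseteq K$ be the resulting set.
The first alternative fails, because $F(s\cup K')\setminus s\in[\varnothing,K']$.
So there is a name $E$ such that $E(Y')\in[s,K]$ and $F(E(Y'))\setminus s=Y'$ for all $Y'\in[\varnothing,K']$.

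By continuity, there are an initial segment $u$ of $K'$ and a set $t\subseteq s$ such that $F(E(Y'))\cap s=t$ for all $Y'\in[u,K'/u]$.
Then every $Y''\in[t\cup u,K'/u]$ satisfies $Y''=F(E(Y''\setminus t))$.
Hence $(t\cup u,K'/u)$ certifies $\Phi_R(0,\cdot)$ by the name $Y''\mapsto A(E(Y''\setminus t))$.
This condition is stronger than $(\varnothing,H)$, a contradiction.
\end{proof}

\begin{theorem}\label{upper}
Every countable model $\M$ of $\CA{2}$ has an extension $\M'$ with the same first-order part such that $\M'\models\CA{2}+\Sigma^1_2\Ram$ and $\Sigma^1_2$ formulas are absolute between $\M$ and $\M'$.
\end{theorem}
\begin{proof}
We build a chain $\M=\M_0\subseteq\M_1\subseteq\cdots$ of countable models of $\CA{2}$.
By bookkeeping, each set $R$ of each model in the chain is treated at some step.

Suppose that $R\in\M_i$ is treated at step $i$.
By Lemma \ref{decide}, some $(\varnothing,H)$ decides $\Phi_R(0,\cdot)$ in $\M_i$.
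If it certifies the formula, put $\M_{i+1}=\M_i$.
Then $H$ is homogeneous in virtue of a $\Pi^1_1$ statement about $H$, $R$ and a name.
If it refutes the formula, put $\M_{i+1}=\M_i[G]$ for a generic filter containing $(\varnothing,H)$.
By Lemma \ref{subsets}, $G$ is homogeneous in $\M_{i+1}$ in virtue of a $\Pi^1_2$ statement.

Let $\M'$ be the union of the chain.
By Lemma \ref{ext}, $\Sigma^1_2$ formulas are absolute between any two members of the chain.
Every set of $\M'$ belongs to some $\M_j$.
So first $\Sigma^1_1$ formulas, and then $\Sigma^1_2$ formulas, are absolute between each $\M_i$ and $\M'$.
It follows that $\M'\models\CA{2}$, and that all the sets chosen above remain homogeneous in $\M'$.
\end{proof}

\section{The $\Pi^1_3$ consequences of $\CA{2}$}

In this section, we put the two bounds together.

\begin{theorem}\label{main1}
$\RR$ and $\DET$ have the same theorems.
Hence $\RR$ axiomatizes the $\Pi^1_3$ consequences of $\CA{2}$.
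\end{theorem}
\begin{proof}
By Theorem \ref{lower}, it is enough to show that $\DET$ is closed under the rule.
Suppose that $\DET$ proves $\forall X\forall Y(\varphi(X,Y)\leftrightarrow\lnot\psi(X,Y))$, where $\varphi$ and $\psi$ are $\Sigma^1_2$.
Put both formulas in the form $\Phi_R(0,Y)$, with $R$ uniformly computable from $X$.
Consider the sentence
\begin{equation}\label{cert}
\forall X\,\exists H\ \bigl((\varnothing,H)\text{ certifies }\varphi(X,\cdot)\text{ or certifies }\psi(X,\cdot)\bigr).
\end{equation}

We claim that $\CA{2}$ proves \eqref{cert}.
Let $\M$ be a countable model of $\CA{2}$, and let $X\in\M$.
By two applications of Lemma \ref{decide}, some $(\varnothing,H)$ decides both formulas.
Suppose that it refutes both, and take a generic filter containing it.
By Lemma \ref{ext}, $\M[G]$ is a model of $\CA{2}$ in which both $\varphi(X,G)$ and $\psi(X,G)$ fail.
This is impossible, since $\CA{2}$ contains $\DET$.
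The claim follows by the completeness theorem.

The sentence \eqref{cert} is $\Pi^1_3$, so $\DET$ proves it by Theorem \ref{cons}.
In $\DET$, any $H$ as in \eqref{cert} is homogeneous for $\varphi(X,\cdot)$.
Thus $\DET$ is closed under the rule.

The second assertion follows from Theorem \ref{cons}, because the axioms of $\DET$ are $\Pi^1_3$.
\end{proof}

\begin{theorem}\label{main2}
The following theories prove the same $\Pi^1_3$ sentences. In particular, they are equiconsistent.
\begin{enumerate}
\item $\CA{2}$,
\item $\ACAo+\Delta^1_2\Ram$,
\item $\ACAo+\Sigma^1_2\Ram$,
\item $\CA{2}+\Sigma^1_2\Ram$,
\item $\CA{1}$ together with the assertion that every $L(X)$ is dominated by some function.
\end{enumerate}
\end{theorem}
\begin{proof}
Theory (5) contains $\DET$ by Lemma \ref{base}, Theorem \ref{step} and induction on $n\in\omega$.
So it proves every $\Pi^1_3$ theorem of (1), by Theorem \ref{cons}.

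Theory (2) contains (5).
Indeed, it contains $\CA{1}$ by Theorem \ref{arith}.
Suppose that no function dominates $L(X)$.
For each $Y$, let $g_Y$ be the $<_X$-least function in $L(X)$ which $Y$ does not outgrow.
The formula $\chi$ of Lemma \ref{color} is then $\Delta^1_2$ and has no homogeneous set.

Clearly, (3) contains (2), and (4) contains (3).

Finally, let $\sigma$ be a $\Pi^1_3$ sentence which is not provable in (1).
Take a countable model $\M$ of $\CA{2}+\lnot\sigma$.
The model $\M'$ of Theorem \ref{upper} satisfies (4).
It also satisfies $\lnot\sigma$, because $\Pi^1_2$ formulas are absolute between $\M$ and $\M'$.
So (4) does not prove $\sigma$.
\end{proof}

We note that the passage from analytic to provably $\Delta^1_2$ classes is a large one.

\begin{corollary}
For every $n$, $\RR$ proves that each set belongs to a coded $\beta$-model of $(\Sigma^0_2)_n\Det$.
Hence $\RR$ is not finitely axiomatizable, and it proves the consistency of $\ACAo$ with Ramsey's theorem for $\Sigma^1_1$ classes.
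\end{corollary}
\begin{proof}
In $\CA{2}$, every coded $\beta_2$-model satisfies the true $\Pi^1_3$ sentence $(\Sigma^0_2)_n\Det$.
So the first assertion is a $\Pi^1_3$ theorem of $\CA{2}$, and Theorem \ref{main1} applies.
The rest follows from G\"odel's second incompleteness theorem and from the fact that $\Sigma^0_2\Det$ implies Ramsey's theorem for $\Sigma^1_1$ classes \cite{Tanaka89,Tanaka91}.
\end{proof}

Since $\Delta^1_2\Ram$ fails in $L$, it is not provable in $\CA{2}$.
Our arguments do not decide the converse implication, and they do not reach the next projective level.

\begin{question}
Does $\ACAo+\Sigma^1_2\Ram$ prove $\Pi^1_2$ comprehension?
\end{question}

\begin{question}
What are the $\Pi^1_3$ consequences of Ramsey's theorem for $\Sigma^1_3$ classes over $\ACAo$?
\end{question}

\end{document}
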